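\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{maintheorem}[prop]{Main Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\newtheorem{remark}[prop]{Remark}
\newtheorem{construction}[prop]{Construction}
\newtheorem{recoll}[prop]{Recollection}
\newtheorem{notation}[prop]{Notation}

\newcommand{\F}{\mathscr{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ofs}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
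\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title{The Ekedahl--Shepherd-Barron--Taylor conjecture\\ in equal characteristic for smooth foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjecture of Ekedahl, Shepherd-Barron and Taylor predicts that the algebraic integrability of a foliation can be tested modulo primes. We prove its analogue in equal characteristic zero for smooth foliations on projective varieties, in every rank and codimension: a family whose closed fibres are algebraically integrable has an algebraically integrable generic fibre, even over $\Qb$. The linear case is due to Andr\'e and Hrushovski. The main new tool is an a priori bound for the holonomy of algebraically integrable foliations near a foliation with Zariski dense leaves.
\end{abstract}

\section{Introduction}

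Let $X$ be a smooth variety in characteristic $0$. A \textit{smooth foliation} on $X$ is a subbundle $\F\subset T_X$ which is stable under the Lie bracket. The formal geometry of such objects is now understood, together with its singular and derived versions in all characteristics. Under finiteness hypotheses, Fu \cite{Fu} identifies partition Lie algebroids with the infinitesimal derived foliations of To\"en and Vezzosi \cite{TV}, and Brantner, Magidson and Nuiten \cite{BMN} integrate them to formal leaf spaces.

The next question, raised in both \cite{Fu} and \cite{BMN}, is when the formal leaves are algebraic. One calls $\F$ \textit{algebraically integrable} if the leaf through a general point is open in its Zariski closure. Equivalently, the field of rational first integrals has transcendence degree equal to the codimension of $\F$. This paper proves a local-to-global principle for this property.

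\subsection{Algebraic leaves in families}

Conjecture F of Ekedahl, Shepherd-Barron and Taylor \cite{ESBT} asserts that a foliation is algebraically integrable if its reduction modulo almost every prime $p$ is closed under $p$-th powers. By the Jacobson correspondence, the hypothesis says that almost every reduction is cut out by rational first integrals. The linear case is the Grothendieck--Katz conjecture.

Replacing $\operatorname{Spec}\mathbb{Z}$ by a variety $S$ over an algebraically closed field $k$ of characteristic $0$, one arrives at the conjecture in equal characteristic: \textit{if the closed fibres of a family of foliations over $S$ are algebraically integrable, then so is the generic fibre.} For uncountable $k$ this follows from the countability of the set of possible degrees. The problem lies in countable fields such as $\Qb$, where the degrees of the leaves could be unbounded on every Zariski dense subset of $S(k)$. For linear differential equations it was solved by Andr\'e \cite{And04} and by Hrushovski \cite{Hru}.

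\begin{df}\label{df:family}
A \textit{family of foliations} over a variety $S$ consists of a projective morphism $X\to S$ with geometrically integral fibres, an open subset $X^\circ\subset X$ which is smooth over $S$ and meets every fibre, and a subbundle $\F\subset T_{X^\circ/S}$ stable under the bracket. It is a \textit{family of smooth foliations} if $X^\circ=X$.
\end{df}

\begin{maintheorem}[Smooth case, \ref{thm:smooth}]\label{main1}
Let $k$ be an algebraically closed field of characteristic $0$, and let $(X,\F)$ be a family of smooth foliations over a $k$-variety $S$. If $\F_s$ is algebraically integrable for every $s\in S(k)$, then the geometric generic fibre is algebraically integrable.
\end{maintheorem}

Thus the algebraicity of the leaves in each closed fibre already forces a common bound for their degrees. Over $\Qb$ we prove a more precise statement, which also allows singularities.

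\begin{maintheorem}[Density, \ref{thm:density}]\label{main2}
Let $(X,\F)$ be a family of foliations over a $\Qb$-variety $S$. Suppose that the geometric generic fibre of $X^\circ$ contains a complete invariant subvariety. If the geometric generic fibre of $\F$ is not algebraically integrable, then the points $s\in S(\Qb)$ for which $\F_s$ is not algebraically integrable are dense in $S(\C)$ for the analytic topology.
\end{maintheorem}

As in the linear case, this moves the arithmetic conjecture to number fields without leaving the class of foliations under consideration.

\begin{corollary}[Corollary \ref{cor:F}]
If Conjecture F holds for smooth foliations of rank $r$ on smooth projective $n$-folds over $\Qb$, then it holds for such foliations over $\C$.
\end{corollary}

\begin{remark}
We do not prove Conjecture F itself. We also leave open its equal characteristic analogue when every closed invariant subvariety of the generic fibre meets the singular locus.
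\end{remark}

\subsection{Strategy of proof}

The linear proofs rest on a finite-dimensional monodromy or Galois group. A nonlinear foliation has only a holonomy pseudogroup, and our task is to extract a finite-dimensional object from it. By passing to invariant subvarieties, we reduce to a generic fibre which is \textit{minimal}, meaning that all its leaves are Zariski dense.

In \S\ref{sec3} we average a Fubini--Study form along the leaves of an algebraically integrable foliation. This gives a transverse K\"ahler form, whose cohomology class we call the \textit{Chow class}. We show that the Chow class is the unique solution of a linear system in the N\'eron--Severi group, in which the degree of the leaves does not appear. A specialization theorem for N\'eron--Severi groups then makes it constant on a dense set of algebraic points.

Section \ref{sec4} contains the main estimate.

\begin{theorem}[Theorem \ref{thm:bound}]\label{thm:intro}
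In a family of smooth foliations, let $\F_{s_\nu}$ be a sequence of algebraically integrable fibres with the same Chow class, converging to a minimal fibre $\F_{s_*}$. Then the linear holonomy of $\F_{s_\nu}$ is bounded, uniformly in $\nu$ and in the leafwise path, and $\F_{s_*}$ is transversely K\"ahler.
\end{theorem}

The proof takes the \textit{geometric} mean of the length of a normal vector along its leaf. This gives a holonomy invariant norm whose curvature is controlled by the Chow class. Minimality and the $L^2$ extension theorem show that the norm is comparable to a fixed one outside a very small set. Cauchy's estimates then remove the small set.

By Molino's theory, the limit carries a non-zero local system of transverse vector fields. This object is algebraic, so it spreads over the family. In \S\ref{sec5} we use its monodromy to construct a first integral of the generic fibre, coming either from a variety of general type or from an abelian variety. This contradicts minimality.

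\subsection{Sources of unbounded degree}

The following examples explain why both a $p$-adic and an archimedean argument enter the proof.

\begin{exa}
Let $E_s$ be a non-isotrivial family of elliptic curves, and consider the linear foliation of slope $\sqrt{-1}$ on $E_s\times E_s$. It is algebraically integrable exactly when $E_s$ has complex multiplication by $\Q(\sqrt{-1})$. These parameters are dense for the analytic topology, but the Picard number jumps at each of them.
\end{exa}

\begin{exa}
Let $(L,\nabla)$ run over the line bundles with connection on a projective curve of positive genus. The induced foliation on $\PP(\mathcal{O}\oplus L)$ is algebraically integrable exactly when $(L,\nabla)$ is torsion. These parameters are Zariski dense and the Picard number never jumps. However, they all have unitary monodromy.
\end{exa}

\subsection{Related works}

\textit{Specialization.} For linear foliations on abelian varieties, Main Theorem \ref{main1} follows from the specialization of endomorphism rings \cite{Mas}. We use the corresponding theorem for N\'eron--Severi groups, due to Andr\'e \cite{And96}, in the $p$-adic form of Maulik and Poonen \cite{MP}. Over $\overline{\mathbb{F}}_p$ the analogous principle fails already for stratified bundles, as Esnault and Langer deduce from an example of Laszlo \cite{EL}.

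\textit{Conjecture F.} Bost \cite{Bost} proves the conjecture under a Liouville condition on the leaves. Recent cases include certain isomonodromy foliations \cite{LL} and several classes in codimension one \cite{Liu}.

\textit{Degrees of leaves.} Lins Neto \cite{LN} showed that the degree of a first integral is not bounded in terms of the degree of a plane foliation and the types of its singularities. For surfaces, see \cite{PS} for bounds involving the genus and \cite{Poi} for an algorithm deciding algebraic integrability. The idea of looking for an invariant subvariety of small degree, rather than bounding the general leaf, appears for plane foliations in \cite{CLP}. Molino's sheaf is used to study transversely K\"ahler foliations in \cite{CT}.

\medskip
\textbf{Conventions.} Varieties are integral, hence non-empty, and $\Qb\subset\C$. From now on \textit{integrable} means algebraically integrable. We normalize $dd^c$ so that $\ofs=dd^c\log\|z\|$ represents the hyperplane class of projective space.

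\section{Preliminaries}\label{sec2}

\subsection{Holonomy}

Let $X\subset\PP^a_\C$ be a smooth projective variety of dimension $n$, with hyperplane class $H$ and K\"ahler form $\omega=\ofs|_X$. Let $\F$ be a smooth foliation of rank $r\ge1$ and codimension $q=n-r$; foliations of rank $0$ are trivially integrable. We give the normal bundle $N=T_X/\F$ the quotient metric $|\cdot|$. A path from $x$ to $y$ inside a leaf induces a germ of biholomorphism between transversals, its \textit{holonomy}. The derivative $N_x\to N_y$ of this germ is its \textit{linear holonomy}.

\begin{df}
A Zariski closed subset is \textit{invariant} if it is a union of leaves. The foliation is \textit{minimal} if $X$ is its only invariant subvariety.
\end{df}

The Zariski closure of a leaf is invariant. So are the irreducible components and the singular locus of an invariant subset. Hence every smooth foliation has a smooth invariant subvariety on which it is minimal. A minimal foliation stays minimal on connected finite \'etale covers. It has no non-constant rational first integral, and it has no compact leaf if $q\ge1$.

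\begin{notation}\label{n:boxes}
Write $B^m_b\subset\C^m$ for the ball of radius $b$. We fix finitely many charts $U_i\cong B^r_4\times B^q_4$, extending to neighbourhoods of their closures, with coordinates $(z,t)$ in which the plaques are the fibres of $t$. We put $U_i^b=B^r_b\times B^q_b$ and require that the $U^1_i$ cover $X$. In a family, we choose these charts to depend holomorphically on the parameter near a given fibre.
\end{notation}

\begin{lemma}\label{lem:extend}
There is $\varepsilon>0$, depending only on the charts and on $\omega$, with the following property. Suppose that all linear holonomy maps have norm at most $M$. Then the holonomy of a leafwise path from $x\in U_i^1$ to $y\in U_j^1$ extends to a map from the ball of radius $\varepsilon/M$ about $t(x)$ into $B_2^q$, all of whose germs are holonomy germs.
\end{lemma}
\begin{proof}
There is $\varepsilon_0>0$ such that, at every point of every $U^1_i\cap U^1_j$, the change of transverse coordinates extends by holonomy to a ball of radius $\varepsilon_0$, with values in $B^q_2$. The holonomy of the path is a composite of such changes. If a partial composite is defined on the ball of radius $\varepsilon/M$, then its derivative there is at most $C_0M$, where $C_0$ compares the coordinate norms with $|\cdot|$. Its image therefore lies within $C_0\varepsilon$ of the image of the centre. For $C_0\varepsilon<\varepsilon_0$ we can compose with the next change of coordinates, and we conclude by induction.
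\end{proof}

\subsection{Integrable foliations}

The next lemma allows singularities.

\begin{lemma}\label{lem:leaf}
Let $X$ be a complex projective variety, and let $\F$ be an integrable smooth foliation on a smooth dense open subset $X^\circ$. Then every leaf in $X^\circ$ is algebraic. If $L\subset X^\circ$ is a compact leaf, then its holonomy group $G$ is finite and acts faithfully on $N_x$ for $x\in L$, and the general leaf has degree $|G|\deg L$.
\end{lemma}
\begin{proof}
Take the closure in the Chow variety of the family of general leaf closures. Every point of $X$ lies on a member of this family. Being a limit of leaf closures, each member has connected support, which meets $X^\circ$ in a union of leaves. This proves the first assertion.

It also shows that a member meeting $L$ is supported on $L$. By properness, the leaves passing close to $L$ stay in a tubular neighbourhood of $L$, and they are coverings of $L$ of bounded degree. Hence a subgroup of finite index in the finitely generated group $\pi_1(L)$ has trivial holonomy. A finite group of holomorphic germs is linearizable, and a general point has an orbit of size $|G|$.
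\end{proof}

\begin{recoll}[Reeb stability, {\cite[Theorem 2.4, Proposition 2.5]{HV}}]\label{rec:reeb}
Let $\F$ be an integrable smooth foliation on a smooth projective $X$. Each leaf has a saturated neighbourhood $U$ and a transversal $T$, on which its holonomy group $G$ acts, with the following properties. There are an unramified $G$-cover $\widetilde U\to U$ and a proper $G$-equivariant holomorphic submersion
\[p:\widetilde U\longrightarrow T,\]
whose fibres are the holonomy covers of the leaves. The leaves are the fibres of a morphism $f:X\to Z$ to a normal projective variety, which is locally $T/G$.

Thus $Z$ is an orbifold. A form on $X$ is \textit{basic} if it is locally pulled back from a transversal. Basic forms are the same as orbifold forms on $Z$, and Hodge theory applies to them \cite{Bai}.
\end{recoll}

\subsection{Spreading out}\label{sec:spread}

Let $S$ be a $\Qb$-variety. A point of $S(\C)$ is \textit{generic} if it lies on no proper closed subvariety defined over $\Qb$. Generic points and algebraic points are both dense for the analytic topology. The fibre over a generic point is a scalar extension of the geometric generic fibre.

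By a \textit{base change} we mean the replacement of $S$ by a smooth variety which is \'etale over it. The preimage of a non-empty analytic open set is again non-empty. We use the following two consequences of Chevalley's theorem.
\begin{enumerate}
\item[(S1)] Suppose that a generic fibre carries an algebraic object satisfying constructible conditions, such as an invariant subvariety or a bundle with connection. Then, after a base change, the whole family carries an object of this kind. A given finite \'etale cover of a generic fibre also spreads out.
\item[(S2)] Suppose that objects of some kind are parametrized by a constructible subset of an $S$-scheme of finite type, and exist over a Zariski dense set of points. Then they exist on the generic fibre.
\end{enumerate}
For example, suppose that $\F_s$ is integrable with general leaf of degree at most $d$, for a Zariski dense set of $s$. Then the generic fibre is integrable. Indeed, the points of $X^\circ$ whose leaf is algebraic of degree at most $d$ form a dense constructible subset.

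\section{The Chow class}\label{sec3}

\subsection{Averaging along the leaves}

Let $\F$ be an integrable smooth foliation of codimension $q\ge1$ on a smooth projective $X$, and let $V$ be the degree of its general leaf. Every fibre of $p:\widetilde U\to T$ has volume $V$ for $\omega^r$.

\begin{construction}\label{c:theta}
For a function $u$ on $\widetilde U$, put $\av{u}=V^{-1}p_*(u\,\omega^r)$. The forms
\[\theta=V^{-1}p_*(\omega^{r+1})\]
glue to a closed basic $(1,1)$-form on $X$. A vector $v\in N_x$ determines, by holonomy, a normal vector $v_y$ at each point $y$ of the holonomy cover of its leaf. Splitting $T_X$ orthogonally as $\F\oplus N$, we find
\begin{equation}\label{e:theta}
|v|^2_\theta=(r+1)\av{|v_y|^2}.
\end{equation}
So $\theta$ is a K\"ahler form on the orbifold $Z$. Since fibre integration commutes with $dd^c$, we have
\begin{equation}\label{e:average}
dd^cu\ge-c\,\omega\quad\Longrightarrow\quad dd^c\av{u}\ge-c\,\theta .
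\end{equation}
The same holds after pulling $p$ back along a holomorphic map to $T$.
\end{construction}

\begin{df}
The \textit{Chow class} of $\F$ is $D=[\theta]$.
\end{df}

The class $VD$ is the image of $H^{r+1}$ under the correspondence $(X\times_ZX)_{\mathrm{red}}$. Hence $D\in\NS(X)_\Q$.

\subsection{Basic classes}

For any smooth foliation, integrable or not, we define the space of \textit{basic classes}
\[\NS(\F)=\ker\big(\NS(X)_\Q\to H^1(X,\Omega^1_X)\to H^1(X,\F^\vee)\big).\]

\begin{prop}\label{prop:linear}
If $\F$ is integrable, then its Chow class is the unique $D\in\NS(\F)$ such that
\begin{equation}\label{e:linear}
D\cdot\xi_1\cdots\xi_{q-1}\cdot H^r=\xi_1\cdots\xi_{q-1}\cdot H^{r+1}\qquad\text{for all }\xi_1,\dots,\xi_{q-1}\in\NS(\F).
\end{equation}
\end{prop}
\begin{proof}
The class of a basic form maps to zero in $H^1(X,\F^\vee)$, so $D\in\NS(\F)$.

We claim that, conversely, every $\xi\in\NS(\F)$ is the class of a basic form. Let $\eta$ be a real $(1,1)$-form representing $\xi$. On each leaf $\eta$ is exact, hence equal to $dd^cu$ for a unique function $u$ of mean zero. Working on the smooth families $\widetilde U\to T$, we see that $u$ is smooth on $X$. After subtracting $dd^cu$, we may assume that $\eta$ vanishes on the leaves.

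Basic classes come from $H^1(X,N^\vee)$, and $\wedge^{q+1}N^\vee=0$. Therefore
\[\int_X\eta^2\wedge\theta^{q-1}\wedge\omega^{r-1}=0.\]
Since $\eta$ vanishes on $\F\times\F$, the integrand is a negative multiple of the squared norm of the component of $\eta$ on $\F\times N$. So this component vanishes too. A closed form which is killed by contraction with $\F$ is basic, and the claim follows.

Now \eqref{e:linear} is Fubini's theorem for $f:X\to Z$. The difference $\xi$ of two solutions satisfies $\int_Z\xi\,\theta^{q-1}=0$, and also $\int_Z\xi^2\,\theta^{q-2}=0$ if $q\ge2$. The Hodge index theorem on $Z$ gives $\xi=0$.
\end{proof}

On an abelian variety, basic classes detect integrability.

\begin{lemma}\label{lem:abelian}
Let $A$ be a complex abelian variety, and let $\F_W$ be the foliation defined by a subspace $W\subset H^0(A,\Omega^1_A)$ of dimension $w\ge1$. Then $\F_W$ is integrable if and only if some $\xi\in\NS(\F_W)$ has $\xi^w\ne0$.
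\end{lemma}
\begin{proof}
View $\xi\in\NS(A)_\Q$ as a hermitian form on $\operatorname{Lie}A$. It is basic if and only if its kernel contains $W^\perp$, and then $\xi^w\ne0$ means that the kernel equals $W^\perp$. The kernel of a rational class is tangent to a subtorus. Conversely, if $W^\perp$ is tangent to an abelian subvariety, pull back an ample class from the quotient.
\end{proof}

\subsection{Algebraic points with generic basic classes}

\begin{prop}\label{prop:generic}
Let $(X,\F)$ be a family of smooth foliations over a $\Qb$-variety $S$. After a base change, there is a subspace $\mathcal{B}\subset\Pic(X)_\Q$ which maps isomorphically onto $\NS(\F_s)$ for all generic $s$, and for all $s$ in a set $\Sigma\subset S(\Qb)$ which is dense in $S(\C)$ for the analytic topology.
\end{prop}
\begin{proof}
After a base change, we may assume that $S$ is affine, and that line bundles $L_1,\dots,L_\rho$ on $X$ give a basis of $\NS_\Q$ of the generic fibre. We may also assume that the spaces $H^1(X_s,\F_s^\vee)$ form a trivial vector bundle on $S$. The classes of the $L_i$ give sections of this bundle. Let $\mathcal{B}$ be the space of rational combinations of the $L_i$ whose section is zero.

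All these data are defined over a number field $K\subset\C$ containing $\sqrt{-1}$. Let $\mathcal{W}\subset\mathcal{O}(S_K)$ be the finite-dimensional $K$-span of the coordinates of the sections. We have $\mathcal{B}\cong\NS(\F_s)$ as soon as
\begin{enumerate}
\item[(a)] the Picard number of $X_s$ is $\rho$, and
\item[(b)] no non-zero element of $\mathcal{W}$ vanishes at $s$.
\end{enumerate}
Both conditions are invariant under conjugation over $K$.

Choose a prime $\fp$ of $K$, above $p$, at which $X\to S$ has a smooth projective model over a smooth model $\mathcal{S}$ with non-empty special fibre. By \cite[Theorem 1.7]{MP}, condition (a) fails only on a nowhere dense subset of $\mathcal{S}(\mathcal{O}_{\C_p})$.

Consider next the set of points of $S(\C_p)$ at which some non-zero element of $\mathcal{W}\otimes_KK_\fp$ vanishes. It is closed, because the projective space of $\mathcal{W}\otimes_KK_\fp$ is compact. It has empty interior, because the points lying over the generic point of $S_{K_\fp}$ are dense in $S(\C_p)$. Hence (a) and (b) hold on a non-empty Galois invariant open set $\Omega\subset S(\C_p)$, which contains points over a finite Galois extension of $K_\fp$.

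Let $U\subset S(\C)$ be non-empty and open. Moret-Bailly's approximation theorem \cite[Th\'eor\`eme 1.3]{MB} gives a point of $S$ over a finite extension of $K$ whose conjugates over $K$ all lie in $U$ at the given complex place, and in $\Omega$ at $\fp$. This point satisfies (a) and (b).
\end{proof}

\section{A bound for the holonomy}\label{sec4}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:bound}
Consider a family of smooth foliations of codimension $q\ge1$ over a smooth complex variety, and a $\Q$-line bundle $D$ on its total space. Let $s_\nu\to s_*$ be a convergent sequence such that $\F_{s_\nu}$ is integrable with Chow class $D|_{X_{s_\nu}}$, and $\F_{s_*}$ is minimal. Then there is a constant bounding the norms of all linear holonomy maps of all the $\F_{s_\nu}$. Moreover, $\F_{s_*}$ admits a closed basic $(1,1)$-form which is positive definite on its normal bundle.
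\end{theorem}

We drop $s_\nu$ from the notation and take $\nu$ large. The letter $C$ denotes positive constants \textit{independent of $\nu$}, which may change from line to line. The degree $V$ may be unbounded, and $C$ does not depend on it.

\subsection{The potential of the Chow class}

Choose a smooth curvature form $\alpha$ for $D$ on the total space, and write
\[\theta=\alpha+dd^c\varphi,\qquad\max_X\varphi=0 .\]
We use the following standard consequence of the submean inequality, applied along chains of charts:
\begin{equation}\label{e:qpsh}
dd^cu\ge-C\omega\quad\Longrightarrow\quad\max_Xu\le\bar u+C,
\end{equation}
where $\bar u$ is the mean of $u$ for $\omega^n$. In particular $\|\varphi\|_{L^1}\le C$. On each chart $U_i$ we also fix a potential $\rho_i$ for $\alpha$, depending smoothly on the parameter.

\begin{lemma}\label{lem:osc}
The oscillation of $\varphi$ on each plaque of each $U_i^3$ is at most $C$.
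\end{lemma}
\begin{proof}
The form $dd^c(\varphi+\rho_i)=\theta$ involves only $dt$ and $d\bar t$. So the derivatives $\partial(\varphi+\rho_i)/\partial z_l$ are holomorphic on $U_i$. Their values on $U_i^3$ are obtained by integrating $\varphi+\rho_i$ against derivatives of a fixed radial bump function, so they are bounded by $C\|\varphi+\rho_i\|_{L^1(U_i)}$.
\end{proof}

Minimality enters only through the next estimate.

\begin{prop}\label{prop:skoda}
For every $P>0$ there is a constant $C$ such that $\int_Xe^{-P\varphi}\omega^n\le C$.
\end{prop}
\begin{proof}
We may assume that $P$ is an even integer. We first construct a section of a fixed line bundle with bounded weighted norm, and then differentiate it along the leaves.

\textbf{Construction of a section.} Choose a linear projection which is finite on $X_{s_*}$. It gives finite maps $\pi:X\to\PP^n$ of degree $d=H^n$ on the nearby fibres. Write $\omega=\pi^*\ofs+dd^c\tau$ with $-C\le\tau\le0$, and choose a positive integer $m$ with $\alpha\le m\omega$. Then $dd^c(\varphi+m\tau)\ge-m\pi^*\ofs$. Let $\psi=\pi_*(\varphi+m\tau)$ be the sum over the fibres of $\pi$, counted with multiplicity. It is continuous and satisfies
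\[dd^c\psi\ge-md\,\ofs,\qquad\psi\circ\pi\le\varphi\le0,\qquad\max\psi\ge\int_{\PP^n}\psi\,\ofs^n\ge-C .\]

After a unitary change of coordinates, $\psi$ attains its maximum at the origin of $\C^n\subset\PP^n$. With $b=Pmd/2$, the function $u=P\psi+b\log(1+\|\zeta\|^2)$ is plurisubharmonic on $\C^n$. The $L^2$ extension theorem \cite{Ohs}, applied to a point, gives an entire function $g$ with
\[g(0)=1,\qquad\int_{\C^n}|g|^2e^{-u}\,\frac{d\lambda}{(1+\|\zeta\|^2)^{n+1}}\le C_ne^{-u(0)},\]
where $C_n$ depends only on $n$. Since $\psi\le0$, the function $g$ is a square integrable section of $\mathcal{O}(b)$ on $\C^n$, so it extends to $\PP^n$.

Let $\sigma$ be the product of $\pi^*g$ and the Jacobian of $\pi$. It is a section of $\Lambda=K_X\otimes\mathcal{O}(b+n+1)$. Changing variables and using $g(0)=1$, we get
\begin{equation}\label{e:section}
\int_X|\sigma|^2e^{-P\varphi}\omega^n\le C,\qquad\int_X|\sigma|^2\omega^n\ge C^{-1}.
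\end{equation}

\textbf{Differentiation along the leaves.} Write $j^\ell\sigma(x)$ for the $\ell$-jet at $x$ of the restriction of $\sigma$ to the leaf through $x$. On the fibre over $s_*$, the equations $j^\ell\sigma'(x)=0$ define a decreasing sequence of Zariski closed subsets of $X_{s_*}\times\PP H^0(X_{s_*},\Lambda)$. Their intersection is empty, because every leaf is Zariski dense. So one of them is empty, say the one of index $\ell$.

The spaces $H^0(X_s,\Lambda)$ form a vector bundle, by Kodaira vanishing. By compactness and \eqref{e:section}, we obtain $|j^\ell\sigma(x)|\ge C^{-1}$ for all $x\in X$ when $\nu$ is large. By Cauchy's estimates, the integral of $|\sigma|^2$ over any plaque of $U_i^3$ meeting $U^1_i$ is then at least $C^{-1}$. Together with Lemma \ref{lem:osc}, this gives
\[\int_{U_i^1}e^{-P\varphi}\omega^n\le C\int_{U_i^3}|\sigma|^2e^{-P\varphi}\omega^n\le C.\qedhere\]
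\end{proof}

\subsection{Geometric means}

\begin{prop}\label{prop:weight}
There is a constant $\kappa$ such that, with $w=e^{-\kappa\varphi}$, every linear holonomy map $\gamma:N_x\to N_{x'}$ satisfies
\[\|\gamma\|\le C\,w(x)\,w(x').\]
\end{prop}
\begin{proof}
Fix a constant $c>0$ such that $dd^c\log|v|\ge-c\omega$ on the complement of the zero section of $N$, and such that the curvature form of $\det N$ lies between $-c\omega$ and $c\omega$.

\textbf{Lengths.} For $0\ne v\in N_x$ put
\[a(v)=\av{\log|v_y|}.\]
This function is invariant under holonomy, and $dd^ca\ge-c\theta$ by \eqref{e:average}. So $a+c\varphi+c\rho_i$ is plurisubharmonic on the complement of the zero section of $N|_{U_i}$.

By Jensen's inequality and \eqref{e:theta}, we have $a(v)\le\log|v|_\theta$. Hence $a\le C+\operatorname{tr}_\omega\theta$ on vectors of bounded length. The integral of $\operatorname{tr}_\omega\theta$ is $n\,D\cdot H^{n-1}$, which is independent of $\nu$. Since $\varphi\le0$, the submean inequality bounds $a+c\varphi$ from above on unit vectors over $U^1_i$. By homogeneity,
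\begin{equation}\label{e:length}
a(v)\le\log|v|-c\varphi(x)+C\qquad(0\ne v\in N_x).
\end{equation}

\textbf{Volumes.} On $\widetilde U$, let $\lambda=\log|\partial_{t_1}\wedge\dots\wedge\partial_{t_q}|$, for coordinates $t$ on $T$. The function
\[\delta=\av{\lambda}-\lambda\]
does not depend on the coordinates, so it is defined on $X$. By \eqref{e:average}, we have $\pm dd^c\delta\ge-c(\theta+\omega)$. Applying \eqref{e:qpsh} to $\pm\delta+c\varphi$ gives
\begin{equation}\label{e:delta}
|\delta-\bar\delta|\le-c\varphi+C .
\end{equation}

We also need a lower bound for $\bar\delta$. The form $e^{2\delta}\omega^n$ is the product of $\omega^r$ with a basic form, and $\delta$ has mean zero on each leaf. Therefore $\int_X\delta e^{2\delta}\omega^n=0$. Writing $\delta_0=\delta-\bar\delta$, we get
\[-\bar\delta\int_Xe^{2\delta_0}\omega^n=\int_X\delta_0e^{2\delta_0}\omega^n\le\int_Xe^{3\delta_0}\omega^n\le C,\]
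by \eqref{e:delta} and Proposition \ref{prop:skoda}. Jensen's inequality gives $\int_Xe^{2\delta_0}\omega^n\ge H^n$. So $-\bar\delta\le C$, and
\begin{equation}\label{e:volume}
-\delta\le-c\varphi+C .
\end{equation}

\textbf{Comparison.} Let $v\in N_x$ be a unit vector and $v'=\gamma v$. Choose an orthonormal basis $e_2,\dots,e_q$ of the orthogonal complement of $v'$ in $N_{x'}$, and put $\beta=v'\wedge e_2\wedge\dots\wedge e_q$. By Hadamard's inequality at each point of the leaf,
\[\log|v'|=\log|\beta|=\av{\log|\beta_y|}-\delta(x')\le a(v')+\sum_{l=2}^qa(e_l)-\delta(x').\]
Since $a(v')=a(v)$, the inequalities \eqref{e:length} and \eqref{e:volume} give $\log|v'|\le-c\varphi(x)-qc\,\varphi(x')+C$. We take $\kappa=qc$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $M\ge1$ be the supremum of the norms of the linear holonomy maps of $\F$. It is finite by Recollection \ref{rec:reeb} and compactness. We must bound it independently of $\nu$.

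Choose a leafwise path whose linear holonomy has norm at least $M/2$. Let $h$ be its holonomy, in the transverse coordinates of two charts, and let $t_0$ be the source point. By Lemma \ref{lem:extend}, $h$ is defined on the ball of radius $\varepsilon/M$ about $t_0$. On this ball both $dh$ and its inverse have norm at most $CM$. By Cauchy's estimates,
\[\|dh(t)-dh(t_0)\|\le CM^2\,\|t-t_0\|\]
on the ball of half the radius. So there is a ball $B$ about $t_0$, of radius $C^{-1}M^{-3}$, on which $h$ is injective and $\|dh\|\ge C^{-1}M$. The real Jacobian of $h$ is at least $C^{-1}M^{-2q}$.

Restrict $w$ to the transversals $\{z=0\}$ of the two charts. Proposition \ref{prop:weight} gives $w(t)\,w(h(t))\ge C^{-1}M$ for $t\in B$. Put $e=8q+1$. By Lemma \ref{lem:osc} and Proposition \ref{prop:skoda}, the integral of $w^{2e}$ over $B^q_2$ is at most $C$ in each chart. Hence
\[M^{e}\cdot M^{-6q}\le C\int_B\big(w(t)^{2e}+w(h(t))^{2e}\big)\le CM^{2q}.\]
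This says that $M\le C$, which is the first assertion.

For the second, take a partition of unity $\chi_j$ subordinate to the $U_j^1$ and smooth in the parameter. Integrating $\chi_j\omega^{r+1}$ over the plaques gives a $(1,1)$-form $\beta_j$ with compact support in $B^q_1$, bounded in $C^\infty$ uniformly in $\nu$. Near a point $t_0$ of the transversal of $U_i^1$, we have
\[\theta=V^{-1}\sum_j\sum_hh^*\beta_j,\]
where $h$ runs over the holonomy germs at $t_0$ with target in the transversal of $U_j^1$. These germs correspond to the plaques of $U^1_j$ lifted to the holonomy cover of the leaf, so there are at most $CV$ of them. By Lemma \ref{lem:extend} and the bound on $M$, their derivatives of each order are uniformly bounded.

Thus the forms $\theta$ are bounded in $C^\infty$ on the transversals. They are uniformly positive, since $|v|_\theta\ge M^{-1}|v|$ by \eqref{e:theta}. A subsequence converges to the required form for $\F_{s_*}$.
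\end{proof}

\begin{df}\label{df:sym}
A \textit{transverse vector field} is a holomorphic section of $N$ which is locally pulled back from a transversal. A \textit{symmetry} of a smooth foliation is a non-zero complex local system $\fa$ of finite rank which is a subsheaf of the sheaf of transverse vector fields.
\end{df}

\begin{corollary}\label{cor:sym}
In Theorem \ref{thm:bound}, the foliation $\F_{s_*}$ has a symmetry.
\end{corollary}
\begin{proof}
The foliation is Riemannian, so Molino's structure theorem applies \cite[Chapter 5 and Appendix D]{Mol}. It says that the real transverse fields whose local flows lie in the closure of the holonomy pseudogroup form a local system of finite rank, whose orbits are the leaf closures. This local system is non-zero, because $\F_{s_*}$ has no compact leaf. The flows are limits of holomorphic maps, so the $(1,0)$-parts of these fields are holomorphic. Their complex span is a local system, since linear relations persist under analytic continuation.
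\end{proof}

\section{Towards algebraic leaves}\label{sec5}

\subsection{From symmetries to first integrals}

By GAGA, a symmetry is an algebraic object. It consists of a vector bundle $E$ with integrable connection and a morphism $E\to N$. The morphism must be horizontal along $\F$ for the Bott connection on $N$, and injective on germs of flat sections. The last condition is witnessed by jets of some finite order. So (S1) applies to symmetries.

\begin{prop}\label{prop:integrals}
For each $q\ge1$ there is an integer $m\ge1$ with the following property. Let $\F$ be an integrable smooth foliation of codimension $q$ on a smooth complex projective variety $X$. Let $\fa$ be a symmetry, with monodromy group $\Gamma$.
\begin{enumerate}
\item[(1)] If $\Gamma$ is not virtually solvable, then for some $1\le l\le q$ a non-constant first integral of $\F$ is the ratio of two sections of $(\Omega^l_X)^{\otimes m}$.
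\item[(2)] Suppose that $\fa$ has rank one, and that either $\Gamma$ is infinite or $\fa$ is generated by a global nowhere vanishing section of $N$. Then some non-zero holomorphic $1$-form on $X$ vanishes on $\F$.
\end{enumerate}
\end{prop}
\begin{proof}
The monodromy of $\fa$ along a leaf is given by the action of its holonomy group on germs of vector fields. It is therefore finite, of order bounded independently of the leaf.

(1) Divide the Zariski closure of $\Gamma$ by the solvable radical of its identity component. The quotient has a non-trivial semisimple identity component $\mathbf{G}$. By Selberg's lemma there is a finite Galois \'etale cover $X'\to X$, with group $Q$, on which we obtain a representation $\pi_1(X')\to\mathbf{G}$ with torsion-free Zariski dense image.

We apply a theorem of Zuo \cite{Zuo}, in the form of Campana, Claudon and Eyssidieux \cite[Th\'eor\`eme 1]{CCE}. Such a representation has a Shafarevich morphism $X'\to\mathrm{Sh}$. This morphism has connected fibres and contracts exactly the connected subvarieties on which the representation has finite image, and $\mathrm{Sh}$ is a normal projective variety of general type.

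In our case the morphism is non-constant and contracts the leaves, so $l=\dim\mathrm{Sh}$ lies between $1$ and $q$. The group $Q$ permutes its fibres, hence acts on $\mathrm{Sh}$. Let $Y$ be an equivariant resolution of $\mathrm{Sh}$, and let $\Delta$ be the branch divisor on $Y/Q$, with coefficients $1-1/e$ given by the ramification indices $e$. Then $(Y/Q,\Delta)$ is klt and $K_{Y/Q}+\Delta$ is big.

For such pairs, $|\lfloor m(K_{Y/Q}+\Delta)\rfloor|$ defines a birational map for an integer $m$ depending only on the dimension \cite[Theorem 1.3]{HMX}. We take a common multiple for all $l\le q$. Then $Y$ has two linearly independent $Q$-invariant $m$-canonical forms. Their pullbacks are $Q$-invariant sections of $(\Omega^l_{X'})^{\otimes m}$, which descend to the required sections on $X$.

(2) By Hodge theory on the orbifold $Z$, it suffices to show that $H^1(Z,\C)\ne0$. If $\Gamma$ is infinite, then a tensor power of $\fa$ is trivial on every fibre of $f$. It descends to a rank one local system of infinite order on $Z$, and we are done.

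In the other case, the section induces a nowhere vanishing $G$-invariant vector field on each chart $T$. Its flow is a one-parameter subgroup of $\Aut^0(Z)$ without fixed points. If $H^1(Z,\mathcal{O}_Z)$ were zero, then $\Aut^0(Z)$ would preserve an ample line bundle and so be a linear algebraic group. The Zariski closure of the flow would then have a fixed point, by Borel's theorem. Hence $H^1(Z,\mathcal{O}_Z)\ne0$.
\end{proof}

\begin{lemma}\label{lem:alb}
Let $\F$ be an integrable smooth foliation on a smooth complex projective $X$. Let $W$ be the space of holomorphic $1$-forms vanishing on $\F$, viewed as forms on $\Alb(X)$. Then the linear foliation $\F_W$ on $\Alb(X)$ is integrable.
\end{lemma}
\begin{proof}
The forms in $W$ are closed, hence basic. So $W\oplus\overline W=f^*H^1(Z,\C)$ is defined over $\Q$, and $W^\perp$ is tangent to a subtorus.
\end{proof}

\subsection{Integrability of the generic fibre}

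\begin{theorem}\label{thm:notminimal}
Let $(X,\F)$ be a family of smooth foliations of codimension $q\ge1$ over a $\Qb$-variety $S$. Suppose that $\F_s$ is integrable for every algebraic point $s$ of a non-empty analytic open set $U\subset S(\C)$. Then the generic fibre is not minimal.
\end{theorem}
\begin{proof}
Suppose that it is minimal. This assumption and the hypothesis are preserved by base change, with $U$ replaced by its preimage. They are also preserved by finite \'etale covers of $X$ with connected fibres over $S$.

\textbf{Construction of a symmetry.} Take $\mathcal{B}$ and $\Sigma$ as in Proposition \ref{prop:generic}. Choose a generic point $s_*\in U$ and points $s_\nu\in\Sigma\cap U$ converging to it. Intersection numbers are constant in the family, so the system \eqref{e:linear} on $\mathcal{B}\cong\NS(\F_{s_\nu})$ does not depend on $\nu$. By Proposition \ref{prop:linear}, the Chow classes of the $\F_{s_\nu}$ all come from one element of $\mathcal{B}$.

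Corollary \ref{cor:sym} gives a symmetry of $\F_{s_*}$. By (S1), we may assume that there is a family of symmetries $\fa_s$ over $S$. Choose again a generic point $s_*\in U$. The monodromy representations of the $\fa_s$ depend holomorphically on $s$ near $s_*$.

\textbf{Non-solvable monodromy.} A virtually solvable subgroup of $\GL_e(\C)$ has a solvable normal subgroup whose index and derived length are bounded in terms of $e$, by theorems of Platonov and Zassenhaus \cite{Weh}. So virtual solvability is expressed by a group law, and it is a closed condition on representations.

If the monodromy of $\fa_{s_*}$ is not virtually solvable, then the same is true at all nearby algebraic points. Proposition \ref{prop:integrals}(1) provides first integrals at these points, parametrized by an $S$-scheme of finite type. By (S2), the generic fibre has a non-constant first integral, contrary to minimality.

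\textbf{Solvable monodromy.} The monodromy of $\fa_{s_*}$ is therefore virtually solvable. By the Lie--Kolchin theorem, a finite \'etale cover of $X_{s_*}$ has a symmetry of rank one. Using (S1), we may assume that all the $\fa_s$ have rank one. Let $\chi_s$ be their monodromy characters, for $s$ in a small ball in $U$. There are two cases.

If $\chi_s$ is constant and of finite order, we pass to the cover on which it is trivial. The generic fibre then has a non-zero global transverse vector field. Its zero locus is invariant, hence empty, and (S1) gives a nowhere vanishing transverse field on every fibre.

Otherwise $\chi_s$ has infinite order on a non-empty open set, because a non-constant holomorphic function does not have constant modulus.

In both cases, Proposition \ref{prop:integrals}(2) shows that the space $W_s$ of holomorphic $1$-forms vanishing on $\F_s$ is non-zero for a Zariski dense set of $s$. After a base change, the $W_s$ form a vector bundle of rank $w\ge1$, and the $\F_{W_s}$ form a family of linear foliations on the abelian varieties $\Alb(X_s)$. By Lemma \ref{lem:alb}, they are integrable at the algebraic points of $U$.

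By Proposition \ref{prop:generic} applied to this family, one of these points has the same basic classes as the generic fibre. Lemma \ref{lem:abelian} now shows that $\F_{W_s}$ is integrable for generic $s$. So $W_s$ is the cotangent space of a non-zero quotient $A$ of $\Alb(X_s)$. The morphism $X_s\to A$ is non-constant and contracts the leaves, again contrary to minimality.
\end{proof}

\begin{theorem}[\textbf{Main Theorem \ref{main2}}]\label{thm:density}
Let $(X,\F)$ be a family of foliations over a $\Qb$-variety $S$, such that the geometric generic fibre of $X^\circ$ contains a complete invariant subvariety. Suppose that $\F_s$ is integrable for every algebraic point $s$ of a non-empty analytic open set $U\subset S(\C)$. Then the geometric generic fibre is integrable.
\end{theorem}
\begin{proof}
Choose a complete invariant subvariety of smallest dimension in the generic fibre of $X^\circ$. It is smooth, and the foliation on it is minimal. After a base change it extends to a smooth projective family $Y\to S$ of invariant subvarieties of $X^\circ$. By Lemma \ref{lem:leaf}, the induced foliation on $Y_s$ is integrable for algebraic $s\in U$. By Theorem \ref{thm:notminimal}, it has codimension zero. In other words, each $Y_s$ is a compact leaf.

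Over a small ball in $U$, the linear holonomy of $Y_s$ is a representation $\varrho_s$ of a fixed group, depending holomorphically on $s$. For algebraic $s$ it has finite image, by Lemma \ref{lem:leaf}. By density, the eigenvalues of each $\varrho_s(\gamma)$ have modulus one for all $s$ in the ball. By the open mapping theorem they are constant.

So the finite representations $\varrho_s$, for $s$ algebraic, have the same character, and their images have the same order $g$. By Lemma \ref{lem:leaf}, the general leaf of $\F_s$ has degree $g\deg Y_s$ for all these $s$. They form a Zariski dense set, so the generic fibre is integrable by \S\ref{sec:spread}.
\end{proof}

\begin{theorem}[\textbf{Main Theorem \ref{main1}}]\label{thm:smooth}
Let $k$ be algebraically closed of characteristic $0$, and let $(X,\F)$ be a family of smooth foliations over a $k$-variety $S$. If all closed fibres are integrable, then so is the geometric generic fibre.
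\end{theorem}
\begin{proof}
For $k=\Qb$ this is a special case of Theorem \ref{thm:density}. In general, after shrinking $S$, the family comes from a family of smooth foliations over a $\Qb$-variety $S_0$ which is smooth over $\operatorname{Spec}R$, for a finitely generated $\Qb$-subalgebra $R\subset k$.

Let $s\in S_0(\Qb)$. There is a subvariety of $S_0$ through $s$ which is dominant and generically finite over $\operatorname{Spec}R$. Its generic point gives a point of $S(k)$, so the foliation over it is integrable. Its leaves specialize in the Chow variety to invariant cycles of the same dimension which cover the fibre over $s$. Hence $\F_s$ is integrable. Theorem \ref{thm:density} now applies to $S_0$, and the geometric generic fibre over $S$ is a scalar extension of the one over $S_0$.
\end{proof}

\begin{corollary}\label{cor:F}
If Conjecture F holds for smooth foliations of rank $r$ on smooth projective $n$-folds over $\Qb$, then it holds for such foliations over $\C$.
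\end{corollary}
\begin{proof}
A complex foliation as in the conjecture has a smooth projective model over a finitely generated subring $R\subset\C$, whose reductions at closed points are closed under $p$-th powers. Its specializations along all homomorphisms $R\to\Qb$ satisfy the hypothesis of the conjecture, so they are integrable. Apply Theorem \ref{thm:smooth} to the spectrum of the $\Qb$-subalgebra of $\C$ generated by $R$.
\end{proof}

\end{document}
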